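\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}
\usepackage[margin=25truemm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\XX}{\mathscr X}
\newcommand{\Kt}{\mathscr K}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sirr}{sirr}
\DeclareMathOperator{\lcm}{lcm}

\title[Stable degree of irrationality of complete intersections]
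{Multiplicativity of the stable degree of irrationality of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Specialization methods now show that many Fano complete intersections are not stably rational.
They say much less about the degree of irrationality.
This invariant is expected to grow like the product of the degrees of the equations, but the known multiplicative bounds concern varieties of general type.

We prove multiplicativity for fixed degrees and all large dimensions, and we prove it stably.
If $3\leq k\leq n-3$ and $n$ is large, a very general complete intersection of multidegree $(d_1,\ldots,d_r)$ in $\Gr_\CC(k,n)$ has stable degree of irrationality exactly $d_1\cdots d_r$.
In any projective variety of large dimension, including projective space, we obtain the lower bound $\prod_i\max\{1,\lfloor d_i/2\rfloor-1\}$.
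\end{abstract}

\maketitle

\section{Introduction}

\subsection{The quantitative rationality problem}
The \emph{degree of irrationality} $\irr(X)$ of a complex variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$.
Its stable version is
\[
  \sirr(X)=\min_{s\geq0}\irr(X\times\PP^s).
\]
Thus $\sirr(X)\leq\irr(X)$, and $X$ is stably irrational exactly when $\sirr(X)\geq2$.

The inequality $\sirr(X)\geq2$ is known for many very general Fano varieties.
Schreieder \cite{S19} proved it for hypersurfaces whose degree is at least logarithmic in the dimension.
Using the motivic method of \cite{NO22}, Yoshino obtained the following analogue.

\begin{proposition}[\cite{Y25}]\label{prop: Yoshino}
For $n\geq5$ and $d\geq3+\log_2(n-3)$, a very general member $X$ of $|\OO(d)|$ on $\Gr_\CC(2,n)$ satisfies $\sirr(X)\geq2$.
\end{proposition}

He points out that his models are not available on $\Gr_\CC(k,n)$ for $k\geq3$.
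More recently, Hotchkiss \cite{H26} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} treated hypersurfaces of degree at least five and of degree four, respectively, in projective spaces of every dimension.
Liang--Xu \cite{LX26} extended their work to complete intersections in products of projective spaces.

The next question is the value of $\sirr(X)$.
Bastianelli--De Poi--Ein--Lazarsfeld--Ullery \cite{BDELU17} proposed that measures of irrationality of complete intersections should be multiplicative in the degrees.
Chen--Church--Zhao \cite{CCZ24} proved bounds of this form when the degrees are large compared with the dimension.
We treat the opposite range.
On Grassmannians the answer is exact.

Throughout, $d_1,\ldots,d_r$ are positive integers and $\delta=d_1\cdots d_r$.

\begin{theorem}[See Theorem \ref{thm: Grassmannian}]\label{thm: main 1}
Suppose that $n\geq(128\,r\log_2 4\delta)^2$.
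Let $X\subset\Gr_\CC(k,n)$ be a very general complete intersection of multidegree $(d_1,\ldots,d_r)$.
\begin{itemize}
\item[(a)] If $3\leq k\leq n-3$, then
\[
  \sirr(X)=\irr(X)=d_1\cdots d_r.
\]
\item[(b)] If $k=2$ or $k=n-2$, then $\prod_i\max\{1,d_i-1\}\leq\sirr(X)\leq\irr(X)\leq d_1\cdots d_r$.
\end{itemize}
\end{theorem}

At the cost of about a factor of two per equation, the ambient variety can be arbitrary.

\begin{theorem}[See Theorem \ref{thm: arbitrary}]\label{thm: main 2}
Let $V$ be a complex projective variety with $\dim V\geq(8\,r\log_2 4\delta)^2$, and let $H$ be very ample on $V$.
If $X$ is the intersection of very general members of $|d_1H|,\ldots,|d_rH|$, then
\[
  \sirr(X)\geq\prod_{i=1}^r\max\{1,\lfloor d_i/2\rfloor-1\}.
\]
\end{theorem}

For instance, in all large dimensions a very general intersection of $r$ quadrics in $\Gr_\CC(3,n)$ has $\sirr=2^r$, and a very general intersection of $r$ sextics in $\PP^n_\CC$ has $\sirr\geq2^r$.
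The same proofs give multiplicative divisibility conditions on the degrees of unirational parametrizations.

The hypotheses depend only logarithmically on $\delta$.
A Fano complete intersection in $\Gr_\CC(k,n)$ or $\PP^n_\CC$ has $\delta\leq n^r$, so for fixed $r$ they hold as soon as $n$ is large.
Since $\max\{1,\lfloor d/2\rfloor-1\}\geq d/5$, we get the following.

\begin{corollary}
Fix $r$.
Apart from finitely many families:
\begin{itemize}
\item[(a)] a very general Fano complete intersection of codimension $r$ in $\Gr_\CC(k,n)$, $3\leq k\leq n-3$, satisfies $\sirr(X)=\irr(X)=\delta$;
\item[(b)] a very general Fano complete intersection of codimension $r$ in $\PP^n_\CC$ satisfies $\delta/5^r\leq\sirr(X)\leq\irr(X)\leq\delta$.
\end{itemize}
\end{corollary}

\subsection{The difficulty of a multiplicative bound}
Three kinds of methods were available, and none gives such a bound directly.
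\begin{itemize}
\item[1.] The methods of \cite{BDELU17}, \cite{CCZ24} and, for hypersurfaces in Grassmannians, Stapleton--Ullery \cite{SU20} use positivity of the canonical bundle.
Our varieties are typically covered by lines.
\item[2.] Chen--Stapleton \cite{CS20} and Fiammengo \cite{F26} bound the irrationality of Fano hypersurfaces by differential forms in positive characteristic.
These bounds require the degree to be comparable with the dimension.
\item[3.] The stable birational volume and unramified cohomology detect stable irrationality.
Their non-vanishing does not by itself bound the degree of a map to projective space beyond two.
\end{itemize}

\subsection{The main points of the proof}
\begin{itemize}
\item[I.] We specialize $X$ to a scheme $X_0$ that is singular along a subvariety $Z$.
This subvariety is generically finite over a product of Fermat curves of large gonality.
Repeated squaring lets us describe it by equations of degree at most two.
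\item[II.] The $i$-th equation of $X_0$ vanishes to order $m_i$ along $Z$, and its leading term is a diagonal form in the normal directions.
The $r$ forms use \emph{the same} normal variables, but their coefficients come from \emph{disjoint} groups of Fermat curves.
This forces the degree of every common zero to be divisible by the product $m_1\cdots m_r$ (Proposition \ref{prop: rigid}).
\item[III.] Consequently an effective zero-cycle of smaller degree that contains the generic point of $Z$ keeps that point when it moves in a rational family.
A map $X\times\PP^s\dashrightarrow\PP^{\dim X+s}$ of smaller degree would move it away (Theorem \ref{thm: criterion}).
\end{itemize}

\subsection{Relationship with earlier constructions}
The idea of a special fiber that is singular along a subvariety cut out by quadrics, with anisotropic normal cone, appears in \cite{BBPZ26}, which builds on \cite{H26} and \cite{S19}.
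That paper also uses products of minors to produce monomial coefficients without raising the degree.
Diagonal forms of higher degree with monomial coefficients were used for torsion orders by Schreieder \cite{S21}, and the valuation argument for one such form is classical.
The specialization of $R$-equivalence is due to Koll\'ar \cite{K04} and Madore.
We combine these ideas with symmetric powers and with systems of forms.
No toroidal model and no cohomology class is needed.

Some questions remain open.
We do not know whether the factors $\lfloor d_i/2\rfloor-1$ can be replaced by about $d_i$ in projective space, and we do not determine the exact value on $\Gr_\CC(2,n)$.
Equations of degree at most five contribute nothing to Theorem \ref{thm: main 2}.
In particular, it does not decide the stable rationality of cubic hypersurfaces.
The constants in the dimension bounds have not been optimized.

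\subsection{Outline of the paper}
Section 2 fixes the notation.
Section 3 introduces diagonal data and studies their special fibers.
Section 4 passes from the special fiber to the very general complete intersection.
Sections 5 and 6 construct diagonal data on arbitrary varieties and on Grassmannians.
Section 7 contains two standard lemmas.

\section{Notation}
\begin{itemize}
\item All fields have characteristic zero, and $k_0$ denotes an algebraically closed field.
\item $\Kt=\bigcup_{l>0}k_0((t^{1/l}))$ is the field of Puiseux series. It is algebraically closed.
\item Let $Y$ be a projective scheme over a field $K$.
\emph{$R$-equivalence} is the equivalence relation on $Y(K)$ generated by $g(\tau)\sim g(\tau')$, where $g\colon\PP^1_K\to Y$ is a $K$-morphism and $\tau,\tau'\in\PP^1(K)$.
\item $\Sym^eY=Y^e/\mathfrak S_e$.
We use the same notation for projective schemes over a base.
In characteristic zero this quotient commutes with base change.
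\item A point $\xi\in(\Sym^eY)(K)$ is a Galois-stable multiset of $e$ points of $Y(\overline K)$.
We say that $\xi$ \emph{contains} $y$ if $y$ is one of them.
This is a closed condition on $(y,\xi)$, because it describes the image of $Y^e$ in $Y\times\Sym^eY$.
\item $\Gr_\CC(k,n)$ is the Grassmannian of $k$-dimensional subspaces of $\CC^n$.
Degrees on it refer to the Pl\"ucker bundle $\OO(1)$.
\end{itemize}

We use two classical facts about curves over an algebraically closed field.
A smooth plane curve of degree $D\geq3$ has gonality $D-1$ (M.~Noether, see \cite{H86}).
If $\Gamma\to C$ is a finite morphism of smooth projective curves, then the gonality of $C$ is at most that of $\Gamma$, as one sees by pushing forward a pencil.

\section{Diagonal data}

\subsection{Definition of diagonal data}
Let $V$ be a projective variety over $k_0$, and let $L_1,\ldots,L_r$ be very ample line bundles on $V$.

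\begin{definition}\label{def: datum}
Let $m_1,\ldots,m_r\geq1$ and $D\geq3$ be integers.
A \textbf{diagonal datum of type $(m_1,\ldots,m_r;D)$} consists of
\begin{itemize}
\item a smooth closed point $p\in V$;
\item a regular system of parameters $(z_a)_{a\in A}$, $(w_j)_{1\leq j\leq N}$ of $\OO_{V,p}$, where $N\geq r$ and $A=A_1\sqcup\cdots\sqcup A_r$ is non-empty;
\item sections $s_i,\sigma_i\in H^0(V,L_i)$ with $\sigma_i(p)\neq0$, for $1\leq i\leq r$.
\end{itemize}
Writing $I=(w_1,\ldots,w_N)\subset\OO_{V,p}$, we require the following.
\begin{itemize}
\item[(1)] For each $a\in A$ there is $z'_a\in\OO_{V,p}$ with $z_a^D+(z'_a)^D\equiv1\pmod I$.
\item[(2)] If $m_i=1$, then $s_i/\sigma_i\equiv w_i\pmod{I^2}$.
\item[(3)] If $m_i\geq2$, then
\[
  s_i/\sigma_i\equiv\sum_{j=1}^N\mu_{ij}w_j^{m_i}\pmod{I^{m_i+1}},
\]
where $\mu_{i1},\ldots,\mu_{iN}$ are pairwise distinct squarefree monomials in the variables $(z_a)_{a\in A_i}$, and $\mu_{ii}=1$.
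\end{itemize}
\end{definition}

To such a datum we attach the following objects.
\begin{itemize}
\item $M=m_1\cdots m_r$.
\item $X_0\subset V$ is the closed subscheme $s_1=\cdots=s_r=0$.
It need not be reduced or of the expected dimension.
\item $E$ is the field of iterated Laurent series over $k_0$ in the variables $z_a$, taken in any fixed order.
It contains $k_0[[z]]$.
It carries a henselian valuation $v$ with residue field $k_0$ and value group $\ZZ^A$, and the $v(z_a)$ form the standard basis.
\item $\zeta\in X_0(E)$ is the point defined by
\[
  \OO_{V,p}\subset k_0[[z,w]]\xrightarrow{\,w\mapsto0\,}k_0[[z]]\subset E.
\]
Since $A\neq\emptyset$, it does not come from $X_0(k_0)$.
\end{itemize}

\subsection{Rigidity of the point $\zeta$}

\begin{proposition}\label{prop: rigid}
Fix a diagonal datum.
\begin{itemize}
\item[(a)] Let $L/E$ be a finite extension.
Suppose that $y\in L^N\setminus\{0\}$ satisfies $\sum_j\mu_{ij}y_j^{m_i}=0$ for every $i$ with $m_i\geq2$.
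Then $M$ divides $[L:E]$.
\item[(b)] Let $E'/E$ be finite, and let $\Gamma$ be a smooth projective integral curve over $E'$ with a finite morphism to $\PP^1_{E'}$ of degree less than $D-1$.
Let $f\colon\Gamma\to(X_0)_E$ be an $E$-morphism.
If $f(\gamma)=\zeta$ for a closed point $\gamma$ with $M\nmid[E(\gamma):E]$, then $f(\Gamma)=\{\zeta\}$.
\item[(c)] Let $e<\min\{M,D-1\}$.
If $\xi\in(\Sym^eX_0)(E)$ contains $\zeta$, then so does every point $R$-equivalent to $\xi$.
\item[(d)] Let $E'/E$ be finite with $M\nmid[E':E]$.
Then the $R$-equivalence class of $\zeta$ in $X_0(E')$ is $\{\zeta\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Each part uses the preceding ones.
\begin{itemize}
\item[(a)] The valuation $v$ extends uniquely to $L$, with $\ZZ^A\subset v(L^*)\subset\Q^A$.
Since $E$ is henselian with algebraically closed residue field of characteristic zero, the index of $\ZZ^A$ in $v(L^*)$ equals $[L:E]$ (see \cite[\S3.3]{EP05}).

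Fix $i$ with $m_i\geq2$.
The vanishing sum $\sum_j\mu_{ij}y_j^{m_i}$ has a non-zero term, so two of its non-zero terms have the same value.
If these have indices $j\neq j'$, then
\[
  v(y_j/y_{j'})=\frac{\epsilon_i}{m_i},\qquad
  \epsilon_i=v(\mu_{ij'})-v(\mu_{ij}).
\]
The monomials are distinct and squarefree.
Hence $\epsilon_i$ is a non-zero vector with entries in $\{0,\pm1\}$, supported on $A_i$.
The class of $\epsilon_i/m_i$ in $(\Q/\ZZ)^A$ therefore has order exactly $m_i$.
As the sets $A_i$ are disjoint, these classes generate a subgroup $\bigoplus_i\ZZ/m_i$ of $v(L^*)/\ZZ^A$.
This subgroup has order $M$.

\item[(b)] Pullback gives a homomorphism $f^*\colon\OO_{V,p}\to\OO_{\Gamma,\gamma}$.
It sends $I$ into the maximal ideal, and the residue of $f^*z_a$ is $z_a\in E$.

Suppose that the $f^*w_j$ are not all zero.
Let $\pi$ be a uniformizer at $\gamma$, let $o\geq1$ be the least order of the $f^*w_j$, and let $y_j\in E(\gamma)$ be the residue of $\pi^{-o}f^*w_j$.
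Then $y\neq0$.
For $m_i\geq2$, divide the equation $f^*(s_i/\sigma_i)=0$ by $\pi^{om_i}$ and take residues.
By Definition \ref{def: datum}(3), we get $\sum_j\mu_{ij}y_j^{m_i}=0$.
This contradicts (a), so $f^*I=0$.

By Definition \ref{def: datum}(1), the pair $(f^*z_a,f^*z'_a)$ now defines a map from $\Gamma$ to the Fermat curve of degree $D$.
Every geometric component of $\Gamma$ has gonality less than $D-1$, so this map is constant on each of them.
Thus all the functions $f^*z_a$ and $f^*w_j$ are algebraic over $E$.
The map $(z,w)$ to affine space is \'etale on an open neighborhood of $p$, and $\zeta$ lies in this neighborhood.
Hence $f$ is constant.

\item[(c)] Let $g\colon\PP^1_E\to(\Sym^eX_0)_E$ be a morphism such that $g(\tau)$ contains $\zeta$ for some $\tau\in\PP^1(E)$.
Take the curves $\Gamma_j$ and the maps $f_j$ of Lemma \ref{lem: Sym}.
For some $j$ there is a closed point $\gamma\in\Gamma_j$ above $\tau$ with $f_j(\gamma)=\zeta$.
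The degree of $\Gamma_j\to\PP^1_E$ is at most $e<D-1$, and $[E(\gamma):E]\leq e<M$.
By (b), $f_j$ is constant.
Therefore $g(\tau')$ contains $\zeta$ for every $\tau'\in\PP^1(E)$.

\item[(d)] Apply (b) to $\Gamma=\PP^1_{E'}$ and its rational points. This is allowed because $D\geq3$.\qedhere
\end{itemize}
\end{proof}

\section{Irrationality of very general complete intersections}

\subsection{Constructing the degeneration}
We first put $X_0$ in a family whose generic fiber is as general as possible and along which $\zeta$ lifts.

\begin{proposition}\label{prop: family}
Fix a diagonal datum over a countable field $k_0$, and a basis of each $H^0(V,L_i)$.
There are sections $S_i\in H^0(V,L_i)\otimes_{k_0}k_0[[t]]$ whose common zero scheme $\XX\subset V_{k_0[[t]]}$ has the following properties.
\begin{itemize}
\item[(a)] The closed fiber of $\XX$ is $X_0$, and the coordinates of $S_1,\ldots,S_r$ are algebraically independent over $k_0$.
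\item[(b)] There is a point $x\in\XX(E[[t]])$ that reduces to $\zeta$ and lies in the smooth locus of $V$.
\end{itemize}
\end{proposition}

\begin{proof}
We take
\[
  S_i=s_i-t^{m_i}\sigma_i+t^{m_i+1}g_i,\qquad g_i\in H^0(V,L_i)\otimes_{k_0}k_0[[t]].
\]
\begin{itemize}
\item[(a)] Clearly $S_i\equiv s_i\pmod t$.
Choose the coordinates of the $g_i$ one at a time.
At each step, algebraic independence excludes only countably many elements of the uncountable ring $k_0[[t]]$.

\item[(b)] Expand $S_i/\sigma_i$ in $k_0[[z,w,t]]$.
Substitute $w_j=t(1+y_j)$ for $j\leq r$ and $w_j=0$ for $j>r$.
The result is $t^{m_i}G_i$ with $G_i\in k_0[[z,t,y_1,\ldots,y_r]]$.
We have $\mu_{ii}=1$, and the other $\mu_{ij}$ lie in the ideal $(z)$.
Hence, for every $i$,
\[
  G_i\equiv(1+y_i)^{m_i}-1\pmod{(z,t)}.
\]
So the $G_i$ vanish at the origin, and their Jacobian matrix with respect to $y$ is $\mathrm{diag}(m_1,\ldots,m_r)$ there.
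By the formal implicit function theorem, the system $G_1=\cdots=G_r=0$ has a solution with $y_j\in(z,t)k_0[[z,t]]$.
This gives a point of $\XX$ with values in $k_0[[z,t]]\subset E[[t]]$.
It reduces to $\zeta$ modulo $t$, and its projection to $V$ factors through $\Spec\OO_{V,p}$.\qedhere
\end{itemize}
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm: criterion}
Let $V$ be a complex projective variety with very ample line bundles $L_1,\ldots,L_r$.
Suppose that there is a diagonal datum of type $(m_1,\ldots,m_r;D)$, and put $M=m_1\cdots m_r$.
Let $X$ be the intersection of very general members of $|L_1|,\ldots,|L_r|$.
\begin{itemize}
\item[(a)] We have $\sirr(X)\geq\min\{M,D-1\}$.
\item[(b)] For every $s\geq0$, every dominant rational map $\PP^{\dim X+s}\dashrightarrow X\times\PP^s$ has degree divisible by $M$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose a countable algebraically closed subfield $k_0\subset\CC$ over which $V$, the $L_i$ and the datum are defined.
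Since $X$ is very general, the coordinates of its equations in $k_0$-bases are algebraically independent over $k_0$.
By Bertini's theorem, $X$ is integral of dimension $|A|+N-r\geq1$, and it is smooth wherever $V$ is.

Take $\XX$ and $x$ from Proposition \ref{prop: family}.
The fields $\CC$ and $\Kt$ are algebraically closed and have the cardinality of the continuum.
By Proposition \ref{prop: family}(a), there is a $k_0$-isomorphism $\CC\cong\Kt$ that takes the equations of $X$ to $S_1,\ldots,S_r$.
We use it to identify $X$ with $\XX_\Kt$.

Fix $s$ and put $b=\dim X+s$.
Any given rational map between $X\times\PP^s$ and $\PP^b$ is defined over $K=k_0((t^{1/l}))$ for some $l$.
Put
\[
  Y=\XX_K,\qquad K'=E((t^{1/l})),\qquad F=K'((u_1))\cdots((u_b)).
\]
Then $x$ gives a smooth $K'$-point of $Y$.
Choose a $K'$-point of $Y\times\PP^s$ above it, with local parameters $u_1,\ldots,u_b$.
Expansion at this point embeds $K'(Y\times\PP^s)$ in $F$.
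Let $\eta\in(Y\times\PP^s)(F)$ be the resulting generic point, and let $\eta_Y\in Y(F)$ be its projection.

We specialize successively along $u_b,\ldots,u_1$, and then along $t^{1/l}$.
In the first $b$ steps we use the constant model of $Y$, and in the last step we use $\XX$.
This process takes $\eta_Y$ to $\zeta$, and it takes points defined over $K$ to points defined over $k_0$.
It also applies to $\Sym^eY$, with the model $\Sym^e\XX$ in the last step.
By Lemma \ref{lem: specialization}, it preserves $R$-equivalence.

\begin{itemize}
\item[(a)] Let $\varphi\colon Y\times\PP^s\dashrightarrow\PP^b_K$ be dominant of degree $e$.
On suitable dense open subsets, $\varphi$ is a finite \'etale cover of some $U\subset\PP^b_K$.
Projecting its fibers to $Y$ defines a morphism $\psi\colon U\to\Sym^eY$.
The point $\psi(\varphi(\eta))\in(\Sym^eY)(F)$ contains $\eta_Y$.

Choose $\theta_0\in U(K)$.
The restriction of $\psi$ to the line through $\varphi(\eta)$ and $\theta_0$ extends to that whole line.
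Thus $\psi(\varphi(\eta))$ is $R$-equivalent to $\psi(\theta_0)$.
After specialization, we obtain a point of $(\Sym^eX_0)(E)$ that contains $\zeta$ and is $R$-equivalent to a point $\xi_0\in(\Sym^eX_0)(k_0)$.

The multiset $\xi_0$ consists of $k_0$-points, so it does not contain $\zeta$.
By Proposition \ref{prop: rigid}(c), $e\geq\min\{M,D-1\}$.

\item[(b)] Let $\varphi\colon\PP^b_K\dashrightarrow Y\times\PP^s$ be dominant of degree $e$, and suppose that $M\nmid e$.
The fiber of $\varphi$ over $\eta$ is \'etale of degree $e$ over $F$.
It therefore has a point $\theta$ whose residue field $F'$ satisfies $M\nmid[F':F]$.
Join $\theta$ by a line to a $K$-point in the domain of $\varphi$.
This shows that $\eta_Y$ is $R$-equivalent in $Y(F')$ to a $K$-point.

A finite extension of a complete discretely valued field is again such a field, and its residue degree divides its degree.
So the $b+1$ specializations extend to $F'$, and they end in a field $E'$ such that $[E':E]$ divides $[F':F]$.
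Thus $M\nmid[E':E]$, while $\zeta$ is $R$-equivalent in $X_0(E')$ to a $k_0$-point.
This contradicts Proposition \ref{prop: rigid}(d).\qedhere
\end{itemize}
\end{proof}

\section{Complete intersections in arbitrary varieties}

\subsection{Fermat curves cut out by quadrics}\label{subsec: Fermat}
Let $c\geq2$ and $D=2^c$.
On the affine space with coordinates $u_0,\ldots,u_c,v_0,\ldots,v_c$, consider the $2c+1$ polynomials
\begin{equation}\label{eq: Fermat}
  u_c+v_c-1,\qquad u_l-u_{l-1}^2,\qquad v_l-v_{l-1}^2\qquad(1\leq l\leq c).
\end{equation}
They vanish at the point where all $u_l=0$ and all $v_l=1$.
Their differentials there are $du_c+dv_c$, $du_l$ and $dv_l-2dv_{l-1}$.
Together with $u_0$, they therefore form a regular system of parameters at this point.
Modulo \eqref{eq: Fermat} we have $u_0^D+v_0^D=1$.

\subsection{Construction of the datum}

\begin{proposition}\label{prop: arbitrary}
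Let $V$ be a complex projective variety, let $H$ be very ample, and let $L_i=\OO_V(d_iH)$.
Suppose that $c\geq2$, that $\dim V\geq(8r(c+1))^2$, and that $1\leq m_i\leq\max\{1,\lfloor d_i/2\rfloor-1\}$ for all $i$.
Then there is a diagonal datum of type $(m_1,\ldots,m_r;2^c)$.
\end{proposition}

\begin{proof}
Put $n=\dim V$.
Choose a smooth point $p$ and a section $\sigma$ of $H$ with $\sigma(p)\neq0$.
Choose local parameters $x_1,\ldots,x_n$ at $p$ in $\sigma^{-1}H^0(V,H)$, and set $\sigma_i=\sigma^{d_i}$.
Every polynomial of degree at most $d_i$ in $x_1,\ldots,x_n$ has the form $s/\sigma_i$ with $s\in H^0(V,L_i)$.

Let $q=\lceil\sqrt n\rceil$.
Let each $A_i$ be a disjoint union of two blocks of $q$ elements, and let $A=\bigsqcup_iA_i$.
Then
\[
  (2c+2)|A|=4r(c+1)q\leq8r(c+1)\sqrt n\leq n.
\]
So we can reserve $2c+2$ of the parameters for each $a\in A$, with no overlaps.
Name them $u_{a,l}$ and $v_{a,l}-1$ for $0\leq l\leq c$.
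Put $z_a=u_{a,0}$ and $z'_a=v_{a,0}$.

Let $w_1,\ldots,w_N$ be the polynomials \eqref{eq: Fermat} for all $a\in A$, together with the parameters that were not reserved.
Each $w_j$ has degree at most two.
At least $|A|\geq r$ of them have degree one, and we list $r$ of those first.
By \S\ref{subsec: Fermat}, $(z,w)$ is a regular system of parameters and Definition \ref{def: datum}(1) holds.

If $m_i=1$, put $s_i=\sigma_iw_i$.
Suppose that $m_i\geq2$.
There are $q^2\geq N$ monomials $z_az_{a'}$ with $a$ in the first block of $A_i$ and $a'$ in the second.
Take $\mu_{ii}=1$, and take distinct such monomials for the $\mu_{ij}$ with $j\neq i$.
The polynomial $\sum_j\mu_{ij}w_j^{m_i}$ has degree at most $2m_i+2\leq d_i$, so it equals $s_i/\sigma_i$ for a section $s_i$.
\end{proof}

\begin{theorem}\label{thm: arbitrary}
Let $V$, $H$ and $X$ be as in Theorem \ref{thm: main 2}, and put $b_i=\max\{1,\lfloor d_i/2\rfloor-1\}$.
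\begin{itemize}
\item[(a)] We have $\sirr(X)\geq b_1\cdots b_r$.
\item[(b)] Every dominant rational map $\PP^{\dim X+s}\dashrightarrow X\times\PP^s$ has degree divisible by $\prod_i\lcm(1,\ldots,b_i)$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume $\delta\geq2$.
Put $c=\lfloor\log_2\delta\rfloor+1$.
Then
\begin{equation}\label{eq: c}
  c\geq2,\qquad 2^c-1\geq\delta,\qquad c+1\leq\log_24\delta.
\end{equation}
Thus Proposition \ref{prop: arbitrary} and Theorem \ref{thm: criterion} apply to every choice of $m_i\leq b_i$.
For (a), take $m_i=b_i$.
For (b), fix a prime $\ell$ and let $m_i$ be the largest power of $\ell$ not exceeding $b_i$.
Then $m_1\cdots m_r$ is the $\ell$-part of $\prod_i\lcm(1,\ldots,b_i)$.
\end{proof}

\section{Application: complete intersections in $\Gr(k,n)$}

Proposition \ref{prop: arbitrary} loses degree twice: the $w_j$ are quadratic, and so are the $\mu_{ij}$.
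On a Grassmannian both losses can be avoided, because a minor of any size has Pl\"ucker degree one.

We use the following notation in this section.
\begin{itemize}
\item Let $c\geq2$, $n\geq(128r(c+1))^2$ and $2\leq k\leq n/2$.
Put $\rho=\min\{k,4\}$ and $q=\lceil\sqrt{3n}\rceil$. Then $q\leq2\sqrt n$.
\item We identify the open cell $\{\sigma\neq0\}$ of a Pl\"ucker coordinate $\sigma$ with the space of $k\times(n-k)$ matrices.
Then $P=\sigma^{-1}H^0(\OO(1))$ is spanned by the minors of all sizes, including the empty minor $1$.
A product of at most $d$ elements of $P$ lies in $\sigma^{-d}H^0(\OO(d))$.
\item Each $A_i$ is a disjoint union of blocks of $q$ elements.
There are two blocks if $k\leq3$, and four blocks if $k\geq4$.
Put $A=\bigsqcup_iA_i$.
\item $T$ is the set of symbols $u_{a,l},v_{a,l}$ with $a\in A$ and $0\leq l\leq c$.
We have
\[
  \rho|T|\leq4(2c+2)\cdot4rq\leq64r(c+1)\sqrt n\leq n/2\leq n-k.
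\]
\item To each pair $(\alpha,\tau)\in\{1,\ldots,\rho\}\times T$ we assign its own column.
The entry of that column in row $\alpha$ is denoted by $\tau^{(\alpha)}$ and called \textbf{marked}.
Each column contains at most one marked entry.
\item $p$ is the matrix in which all $v^{(\alpha)}_{a,l}$ equal $1$ and all other entries equal $0$.
\item $z_a=u^{(1)}_{a,0}$ and $z'_a=v^{(1)}_{a,0}$.
\item $w_1,\ldots,w_N$ are the following functions, with those of type (i) listed first:
\begin{itemize}
\item[(i)] $u^{(1)}_{a,c}+v^{(1)}_{a,c}-1$, for $a\in A$;
\item[(ii)] $u^{(1)}_{a,l}-u^{(1)}_{a,l-1}u^{(2)}_{a,l-1}$ and $v^{(1)}_{a,l}-v^{(1)}_{a,l-1}v^{(2)}_{a,l-1}$, for $a\in A$ and $1\leq l\leq c$;
\item[(iii)] $\tau^{(\alpha)}-\tau^{(1)}$, for $\tau\in T$ and $2\leq\alpha\leq\rho$;
\item[(iv)] the unmarked entries.
\end{itemize}
As before, $I=(w_1,\ldots,w_N)$.
\end{itemize}

The functions (iii) and (iv) are independent linear forms, and they cut out a linear space with coordinates $\tau^{(1)}$.
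On this space, (i) and (ii) become the polynomials \eqref{eq: Fermat}.
So $(z,w)$ is a regular system of parameters at $p$, and Definition \ref{def: datum}(1) holds with $D=2^c$.

\begin{proposition}\label{prop: minors}
Let $\nu$ be a monomial of degree $h\geq0$ in the variables $z_a$.
\begin{itemize}
\item[(a)] If $h\leq\rho$, there is $\{\nu\}\in P$ with $\{\nu\}\equiv\nu\pmod I$.
\item[(b)] If $h\leq\rho-2$, then for each $j$ there is $[\nu w_j]\in P$ with $[\nu w_j]\equiv\nu w_j\pmod{I^2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a square submatrix, with its rows and columns ordered in some way, whose off-diagonal entries are all unmarked.
A non-trivial permutation moves at least two indices.
Hence the determinant is congruent modulo $I^2$ to the product of the diagonal entries, and this product lies in $P+I^2$.
In particular, any product of marked entries from distinct rows lies in $P+I^2$.

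Write $\nu=z_{a_1}\cdots z_{a_h}$.
For distinct rows $\beta_1,\ldots,\beta_h\in\{1,\ldots,\rho\}$, put
\[
  \widetilde\nu=u^{(\beta_1)}_{a_1,0}\cdots u^{(\beta_h)}_{a_h,0}.
\]
By (iii), $\widetilde\nu\equiv\nu\pmod I$.
\begin{itemize}
\item[(a)] For any choice of the rows, $\widetilde\nu\in P+I^2$.
\item[(b)] Since $\widetilde\nu w_j\equiv\nu w_j\pmod{I^2}$, it suffices to choose the rows so that $\widetilde\nu w_j\in P+I^2$.
As $h\leq\rho-2$, we can avoid any two given rows.

If $w_j$ has type (i), (ii) or (iii), it involves at most two rows, and each of its monomials is a product of marked entries from distinct rows.
If we avoid those rows, each monomial of $\widetilde\nu w_j$ is again such a product.

If $w_j$ is an unmarked entry, we avoid its row.
We also avoid the row of the marked entry in its column, if there is one.
Then $w_j$ and the factors of $\widetilde\nu$ lie in distinct rows and distinct columns.
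All other entries of the submatrix they span are unmarked, so $\widetilde\nu w_j\in P+I^2$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{prop: Grassmannian}
Put $b_i=d_i$ if $k\geq3$, and $b_i=\max\{1,d_i-1\}$ if $k=2$.
For any $1\leq m_i\leq b_i$, the line bundles $L_i=\OO(d_i)$ on $\Gr_\CC(k,n)$ admit a diagonal datum of type $(m_1,\ldots,m_r;2^c)$.
\end{proposition}

\begin{proof}
Take $p$, $z$ and $w$ as above, and put $\sigma_i=\sigma^{d_i}$.
If $m_i=1$, put $s_i=\sigma_iw_i$.
This is a section of $L_i$, because $i\leq r\leq|A|$ and so $w_i$ has type (i).

Suppose that $m_i\geq2$.
Consider the monomials formed by one variable from each block of $A_i$.
There are $q^2\geq3n$ of them if $k\leq3$, and $q^4\geq9n^2$ if $k\geq4$.
In both cases their number is at least $k(n-k)\geq N$.
Take $\mu_{ii}=1$, and take distinct such monomials for the $\mu_{ij}$ with $j\neq i$.

If $k\geq3$, then $\deg\mu_{ij}\leq2(\rho-2)$.
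So we can write $\mu_{ij}=\nu_{ij}\nu'_{ij}$ with both factors of degree at most $\rho-2$.
Using Proposition \ref{prop: minors}(b), define
\[
  s_i/\sigma_i=\sum_{j=1}^N[\nu_{ij}w_j]\,[\nu'_{ij}w_j]\,[w_j]^{m_i-2}.
\]
If $k=2$, then $\deg\mu_{ij}\leq2=\rho$, and we define
\[
  s_i/\sigma_i=\sum_{j=1}^N\{\mu_{ij}\}\,[w_j]^{m_i}.
\]
In both cases each term is a product of at most $d_i$ elements of $P$, so $s_i\in H^0(\OO(d_i))$.
Each term is congruent to $\mu_{ij}w_j^{m_i}$ modulo $I^{m_i+1}$, which gives Definition \ref{def: datum}(3).
\end{proof}

We can now prove Theorem \ref{thm: main 1}.

\begin{theorem}\label{thm: Grassmannian}
Let $2\leq k\leq n-2$ and $n\geq(128\,r\log_24\delta)^2$.
Let $X\subset\Gr_\CC(k,n)$ be a very general complete intersection of multidegree $(d_1,\ldots,d_r)$.
Put $b_i=d_i$ if $3\leq k\leq n-3$, and $b_i=\max\{1,d_i-1\}$ otherwise.
\begin{itemize}
\item[(a)] We have $b_1\cdots b_r\leq\sirr(X)\leq\irr(X)\leq d_1\cdots d_r$.
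\item[(b)] Every dominant rational map $\PP^{\dim X+s}\dashrightarrow X\times\PP^s$ has degree divisible by $\prod_i\lcm(1,\ldots,b_i)$.
\end{itemize}
\end{theorem}

\begin{proof}
By duality we may assume $k\leq n/2$. Then $r\leq n-k$.

For the upper bound, project the open cell onto $\A^{k(n-k)-r}$ by forgetting $r$ entries of the first row.
Every minor is affine-linear in these entries, and $P$ contains both $1$ and the entries themselves.
Hence the sections of $\OO(d_i)$ restrict on each fiber $\A^r$ to exactly the polynomials of degree at most $d_i$.
By B\'ezout's theorem, a general $X$ meets a general fiber in $\delta$ reduced points.
Thus $\irr(X)\leq\delta$.

For the remaining assertions we may assume $\delta\geq2$, and we choose $c$ as in \eqref{eq: c}.
Proposition \ref{prop: Grassmannian} and Theorem \ref{thm: criterion} then apply to every choice of $m_i\leq b_i$.
Taking $m_i=b_i$ gives
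\[
  \sirr(X)\geq\min\{b_1\cdots b_r,\,2^c-1\}=b_1\cdots b_r.
\]
Taking for $m_i$ the largest power of a fixed prime not exceeding $b_i$, and letting the prime vary, gives (b).
\end{proof}

\section{Appendix}
The two lemmas below are standard.
We give proofs because we apply them to schemes that may be singular, non-reduced or non-flat.

\subsection{A lemma on $R$-equivalence}

\begin{lemma}[cf.\ \cite{K04}]\label{lem: specialization}
Let $\OO$ be a complete discrete valuation ring with fraction field $K$ and residue field $\kappa$, and let $Y$ be a projective $\OO$-scheme.
The reduction map $Y(K)=Y(\OO)\to Y(\kappa)$ sends $R$-equivalent points to $R$-equivalent points.
\end{lemma}

\begin{proof}
A morphism $\PP^1_K\to Y_K$ extends to an $\OO$-morphism $S\to Y$, where $S$ is obtained from $\PP^1_\OO$ by finitely many blow-ups of closed points of the closed fiber.
Points of $\PP^1(K)$ extend to sections of $S$.
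So it suffices to show that all $\kappa$-points of $S_\kappa$ are $R$-equivalent in $S_\kappa$.

This is clear for $\PP^1_\OO$.
Suppose that it holds for $S$, and let $S'\to S$ be the blow-up of a closed point $y$.
Given two $\kappa$-points of $S'_\kappa$, join their images by a chain of non-constant morphisms $\PP^1_\kappa\to S_\kappa$.
Each of these morphisms lifts to $S'_\kappa$.
The lifted chain can break only at two distinct $\kappa$-points above $y$.
If that happens, $y$ is $\kappa$-rational, and the two points lie on the exceptional curve $\PP^1_\kappa$.
Inserting this curve repairs the chain.
\end{proof}

\subsection{A lemma on symmetric powers}

\begin{lemma}\label{lem: Sym}
Let $Y$ be a projective scheme over a field $K$, and let $g\colon\PP^1_K\to\Sym^eY$ be a morphism.
There are smooth projective integral curves $\Gamma_1,\ldots,\Gamma_e$ over $K$, finite morphisms $\Gamma_j\to\PP^1_K$ of degree at most $e$, and morphisms $f_j\colon\Gamma_j\to Y$ with the following property.
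For each $\tau\in\PP^1(K)$, there are geometric points $\gamma_j$ of $\Gamma_j$ above $\tau$ such that $g(\tau)$ is the multiset $\{f_1(\gamma_1),\ldots,f_e(\gamma_e)\}$.
\end{lemma}

\begin{proof}
At the generic point of $\PP^1_K$, the map $g$ gives a Galois-stable multiset $y_1,\ldots,y_e\in Y(\Omega)$, where $\Omega/K(\PP^1)$ is a finite Galois extension.
Let $\Omega_j$ be the fixed field of the stabilizer of $y_j$.
The orbit of $y_j$ has at most $e$ elements, so $[\Omega_j:K(\PP^1)]\leq e$.

Let $\Gamma$ and $\Gamma_j$ be the normalizations of $\PP^1_K$ in $\Omega$ and $\Omega_j$.
Since $Y$ is projective, $y_j$ extends to a morphism $f_j\colon\Gamma_j\to Y$.
The two composites $\Gamma\to\prod_j\Gamma_j\to Y^e\to\Sym^eY$ and $\Gamma\to\PP^1_K\to\Sym^eY$ agree at the generic point, so they agree everywhere.
Given $\tau$, take for $\gamma_j$ the images of one geometric point of $\Gamma$ above $\tau$.
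\end{proof}

\end{document}
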